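\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[top=3.2cm, bottom=3.2cm, left=3.4cm, right=3.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\lB}{\mathbb{B}}
\newcommand{\lC}{\mathbb{C}}
\newcommand{\lK}{\mathbb{K}}
\newcommand{\lL}{\mathbb{L}}
\newcommand{\lR}{\mathbb{R}}
\newcommand{\lZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakW}{\mathfrak{W}}

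\begin{document}
\title[$KK$-equivalence for $q$-Gaussian algebras]
{$KK$-equivalence for $q$-Gaussian $\Cs$-algebras\\ and stability of Wick algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $q$-Gaussian $\Cs$-algebra, for any $-1<q<1$ and any finite or countable
number of generators, is $KK$-equivalent to $\lC$, and hence has no nontrivial projection.
The proof carries Hasegawa's $\Cs$-algebraic form of the Julg--Valette construction over to
Yang--Baxter deformed Fock spaces. We also show that the universal $\Cs$-algebra of the Wick
relations of any strictly contractive Yang--Baxter operator in finite dimensions is a
Cuntz--Toeplitz algebra.
\end{abstract}
\maketitle

\section{Introduction}\renewcommand{\thetheorem}{\Alph{theorem}}

In \cite{BS-91}\cite{BS-94} Bo\.zejko and Speicher realized the relations
$\ell_i^*\ell_j=\delta_{ij}+q\ell_j\ell_i^*$, $-1<q<1$, and their Yang--Baxter generalizations
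on deformed Fock spaces. Their construction raises two basic $\Cs$-algebraic problems:
\begin{itemize}
\item[(1)] to compute the $K$-theory of the \emph{$q$-Gaussian $\Cs$-algebra} generated by the
operators $\ell_i+\ell_i^*$, and in particular to decide whether a self-adjoint polynomial in
these operators can have a gap in its spectrum;
\item[(2)] to decide whether the universal $\Cs$-algebra of the relations is always the
Cuntz--Toeplitz algebra (the stability problem of J{\o}rgensen, Schmitt and Werner
\cite{JSW-94}\cite{JSW-95}).
\end{itemize}
For $q=0$ the algebra in (1) is a reduced free product, and its $K$-theory is given by Germain's
theorem \cite{Germain}. Guionnet and Shlyakhtenko \cite{GS} proved that, for finitely many
generators, the algebra does not change as long as $|q|$ stays below a small threshold depending
on the number of generators; see \cite{Nelson}\cite{NZ} for the non-tracial and mixed versions.
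With infinitely many generators the algebra does change for every $q\neq0$ \cite{BCKW}. To our
knowledge, problem (1) for two or more generators has been solved only in the perturbative range.

Problem (2) was solved in \cite{JSW-94}\cite{JSW-95} for small deformations ($|q|<\sqrt2-1$ in the
scalar case). After work of Dykema--Nica \cite{DN} and Kennedy--Nica \cite{KN}, Kuzmin
\cite{Kuzmin} proved that for every scalar $q$ the \emph{image} of the universal algebra in the
Fock representation is the Cuntz--Toeplitz algebra. His theorem leaves open whether that
representation is faithful, and it does not cover non-scalar deformations such as
$a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$.

\medskip
Our starting point is Hasegawa's proof \cite{Hasegawa} that full and reduced amalgamated free
products are $KK$-equivalent (see also Fima--Germain \cite{FG}). He replaces the vertices and edges
in Julg--Valette's construction \cite{JV} by two $\Cs$-correspondences, joins them by an isometry
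whose cokernel is one copy of the algebra, and deforms the left action by a rotation. The decisive
step is to show, by finding a suitable cyclic subspace, that the rotated actions are continuous for
the reduced norm. The $q$-Gaussian variables are not free, so his theorem does not apply to them.
We will see that each step of his proof nevertheless has a counterpart on a deformed Fock space.

Let us fix the setting. Let $H$ be a complex Hilbert space of dimension $1\le d<\infty$. A
\emph{twist} is a self-adjoint operator $T$ on $H\otimes H$ with $\|T\|<1$ and
$(T\otimes1)(1\otimes T)(T\otimes1)=(1\otimes T)(T\otimes1)(1\otimes T)$. Let $\ell(h)$, $h\in H$,
be the left creation operators on the $T$-deformed Fock space (see \S\ref{ss-fock}), and put
$s(h)=\ell(h)+\ell(h)^*$. We call a real-linear subspace $H_\lR\subset H$ \emph{$T$-invariant} if
for each $h\in H_\lR$ there are finitely many self-adjoint operators $y_m$ on $H$ and vectors
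$h_m\in H_\lR$ such that
\begin{equation}\label{eq-inv}
T(h\otimes\xi)=\sum_m y_m\xi\otimes h_m\qquad(\xi\in H).
\end{equation}

\begin{theorem}\label{thm-KK}
Let $T$ be a twist, let $H_\lR$ be $T$-invariant, and let $A$ be the unital $\Cs$-algebra
generated by $s(H_\lR)$. Then the unital inclusion $\iota:\lC\to A$ is a $KK$-equivalence.
\end{theorem}

If $T$ is $q$ times the flip, every real subspace is $T$-invariant. This gives the finitely
generated $q$-Gaussian and $q$-Araki--Woods \cite{Hiai} $\Cs$-algebras. If
$T(e_j\otimes e_i)=q_{ij}e_i\otimes e_j$ for a real symmetric matrix $Q=(q_{ij})$, then $\lR^d$ is
$T$-invariant. This gives the \emph{mixed $q$-Gaussian $\Cs$-algebra} $A_Q=\Cs(1,s(e_i))$, which is
the $q$-Gaussian algebra when $q_{ij}\equiv q$. The same definition makes sense for infinite
matrices, and the vacuum state $\tau$ is a faithful trace on $A_Q''$ \cite[\S4]{BS-94}.

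\begin{corollary}\label{cor-gauss}
Let $Q$ be a finite or countably infinite real symmetric matrix with $\sup|q_{ij}|<1$.
\begin{itemize}
\item[(i)] The inclusion $\lC\to A_Q$ is a $KK$-equivalence. In particular, $A_Q$ satisfies the
UCT, $K_0(A_Q)=\lZ[1]\cong\lZ$ and $K_1(A_Q)=0$.
\item[(ii)] The only projections in $A_Q$ are $0$ and $1$. The spectrum of a self-adjoint element
of $M_n(A_Q)$ has at most $n$ connected components, and their masses for the normalized trace are
multiples of $1/n$.
\end{itemize}
\end{corollary}

The subspace $H_\lR=H$ is $T$-invariant for every twist, so Theorem \ref{thm-KK} also applies to
$\calT=\Cs(\ell(H))$. Together with a norm estimate valid in all representations, this solves
problem (2). Fix an orthonormal basis $(e_i)$ of $H$, put
$T^{ik}_{jl}=\langle e_i\otimes e_k,T(e_j\otimes e_l)\rangle$, and let $\frakW$ be the universal
unital $\Cs$-algebra generated by $a_1,\dots,a_d$ subject to the \emph{Wick relations}
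\begin{equation}\label{eq-wick}
a_i^*a_j=\delta_{ij}1+\sum_{k,l}T^{ik}_{jl}a_ka_l^* .
\end{equation}

\begin{theorem}\label{thm-wick}
For every twist $T$ the Fock representation $\lambda:\frakW\to\calT$ is faithful, and $\frakW$ is
isomorphic to the Cuntz--Toeplitz algebra $\calE_d$. In particular, this holds for the relations
$a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$ whenever $q_{ji}=\overline{q_{ij}}$ and $|q_{ij}|<1$.
\end{theorem}

Inner products are linear in the second variable. We write $\lB$ and $\lK$ for bounded and compact
operators, $\lL_A$ for adjointable operators on a Hilbert $A$-module, and $\otimes$ for the minimal
tensor product of $\Cs$-algebras. We fix $0<\theta<1$ with $\|T\|\le\theta$, and set
$C=\prod_{k\ge1}(1-\theta^k)^{-1}$.

\section{Preliminaries}
\setcounter{theorem}{0}\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}

\subsection{Deformed Fock spaces}\label{ss-fock}
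Let $T_i$ denote $T$ acting on the legs $i,i+1$ of $H^{\otimes n}$. For a permutation
$\sigma\in\frakS_n$ with reduced expression $\sigma_{i_1}\cdots\sigma_{i_p}$, the operator
$T_\sigma=T_{i_1}\cdots T_{i_p}$ depends only on $\sigma$. By \cite[Theorem 2.3]{BS-94} the
operator $P_n=\sum_{\sigma\in\frakS_n}T_\sigma$ is strictly positive. Let $F_n$ be $H^{\otimes n}$
with the inner product $\langle\,\cdot\,,P_n\,\cdot\,\rangle$. The deformed Fock space is
$F=\bigoplus_{n\ge0}F_n$, where $F_0=\lC\Omega$. An operator commuting with $P_n$ has the same norm
and the same adjoint for the deformed and the undeformed inner product.

Let $D_{n,m}\subset\frakS_{n+m}$ consist of the shortest representatives of the cosets
$(\frakS_n\times\frakS_m)\sigma$. These are the permutations which move $n$ chosen legs to the
front and keep the order within both groups of legs. With $R_{n,m}=\sum_{\sigma\in D_{n,m}}T_\sigma$
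one has $P_{n+m}=(P_n\otimes P_m)R_{n,m}$. Hence the concatenation map
\[
\mu_{n,m}:F_n\otimes F_m\to F_{n+m},
\]
which is the identity of the underlying vector space, has adjoint $R_{n,m}$. The norm of the
positive operator $\mu_{n,m}^*\mu_{n,m}$ is the spectral radius of $R_{n,m}$, so
\begin{equation}\label{eq-upper}
\|\mu_{n,m}\|^2\le\sum_{\sigma\in D_{n,m}}\theta^{|\sigma|}\le C .
\end{equation}
In particular the creation operators $\ell(h)\xi=h\otimes\xi$ and $r(h)\xi=\xi\otimes h$ are
bounded. Put $\ell_i=\ell(e_i)$ and $r_i=r(e_i)$. Their adjoints are read off from
\[
R_{1,n}=1+T_1+T_1T_2+\dots+T_1\cdots T_n,\qquad
R_{n,1}=1+T_n+T_nT_{n-1}+\dots+T_n\cdots T_1 .
\]
The identity $R_{1,n}=1+T_1(1\otimes R_{1,n-1})$ says that the $\ell_i$ satisfy \eqref{eq-wick}.
Define degree-preserving operators $\kappa_{ji}$ on $F$ by
\[
T_n\cdots T_1(e_i\otimes\xi)=\sum_j\kappa_{ji}\xi\otimes e_j\quad(\xi\in F_n),\qquad
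\kappa_{ji}\Omega=\delta_{ij}\Omega .
\]
The braid relation gives $T_n\cdots T_1(1\otimes P_n)=(P_n\otimes1)T_n\cdots T_1$, so $\kappa_{ji}$
commutes with $P_n$. Using also $R_{n,1}=1\otimes R_{n-1,1}+T_n\cdots T_1$, we get
\begin{equation}\label{eq-comm}
[r_j,\ell_i]=0,\qquad[r_j^*,\ell_i]=\kappa_{ji},\qquad\|\kappa_{ji}|_{F_n}\|\le\theta^n .
\end{equation}
Thus $\kappa_{ji}$ is compact. For scalar $q$ this compactness was exploited by Shlyakhtenko
\cite{Shlyakhtenko}.

For any family $(a_i)$ we write $a(e_{i_1}\otimes\dots\otimes e_{i_n})=a_{i_1}\cdots a_{i_n}$ and
$a(\Omega)=1$, and extend linearly. The relations \eqref{eq-wick} allow one to \emph{normally order}
every $*$-polynomial in the $a_i$, that is, to write it as a sum of terms $a(\xi)a(\eta)^*$, without
raising its degree. The next lemma is the familiar uniqueness of the Fock representation
(cf.~\cite{JSW-95}). It replaces the freeness criterion used in \cite{Hasegawa}.

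\begin{lemma}\label{lem-wold}
Let $a_1,\dots,a_d$ be bounded operators on $\calH=\bigoplus_{n\ge0}\calH_n$ which satisfy
\eqref{eq-wick} and $a_i\calH_n\subset\calH_{n+1}$. Put $N=\bigcap_i\ker a_i^*$. Then
$\xi\otimes\zeta\mapsto a(\xi)\zeta$ defines a unitary $F\otimes N\to\calH$ which intertwines
$\ell_i\otimes1$ and $a_i$.
\end{lemma}
\begin{proof}
The compression of $a(\xi)^*a(\eta)$ to $N$ is the constant term of a normally ordered form of this
element. Applying this to $\Omega\in F$, we see that the constant is $\langle\xi,\eta\rangle$. So
the map is isometric. It is onto by induction on $n$, because the orthogonal complement of
$\sum_ia_i\calH_{n-1}$ in $\calH_n$ lies in $N$.
\end{proof}

Reversing the order of all tensors exchanges left and right creation operators and conjugates $T$
by the flip. Hence the lemma has a mirror version for the relations satisfied by the $r_i$.

\subsection{An inversion formula}
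Let $\calM=\prod_{k,l}\lB(F_l,F_k)$ be the space of all block matrices; it contains $\lB(F)$. For
$Z\in\lB(F_m)$ define $\Phi_Z:\calM\to\calM$ by
\[
\Phi_Z(X)_{k+m,l+m}=\mu_{k,m}(X_{kl}\otimes Z)\mu_{l,m}^*,
\]
the remaining entries being zero. By \eqref{eq-upper}, $\|\Phi_Z(X)\|\le C\|Z\|\|X\|$ for
$X\in\lB(F)$. Let $\Delta_j=T_{w_j}\in\lB(F_j)$, where $w_j$ is the longest element of $\frakS_j$.
Since $\Delta_jT_i=T_{j-i}\Delta_j$, this operator commutes with $P_j$, and so
$\|\Delta_j\|\le\theta^{j(j-1)/2}$. Put
\[
\Phi=\sum_{m\ge0}\Phi_{1_{F_m}},\qquad\Psi=\sum_{j\ge0}(-1)^j\Phi_{\Delta_j}.
\]
Both sums are finite in each entry, and $\Psi$ restricts to a bounded map on $\lB(F)$. The next
lemma is a form of the antipode identity for braided tensor algebras (cf.~\cite{Majid}).

\begin{lemma}\label{lem-inverse}
The maps $\Phi$ and $\Psi$ are mutually inverse.
\end{lemma}
\begin{proof}
The map $\Phi$ is unitriangular, hence injective, so it is enough to show $\Phi\Psi=\id$.
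Associativity of concatenation gives $\Phi_{Z'}\Phi_Z=\Phi_{\mu(Z\otimes Z')\mu^*}$. Thus we need
\[
\sum_{j=0}^n(-1)^j(\Delta_j\otimes1)R_{j,n-j}=0\qquad(n\ge1).
\]
For $0\le j<n$ let $E_j$ be the sum of the $T_\sigma$ over all $\sigma\in\frakS_n$ with left descent
set $\{1,\dots,j\}$, and put $E_{-1}=E_n=0$. A permutation lies in $(w_j\times1)D_{j,n-j}$ exactly
when its left descents other than $j$ are $1,\dots,j-1$. Hence
$(\Delta_j\otimes1)R_{j,n-j}=E_{j-1}+E_j$, and the sum telescopes.
\end{proof}

We will use the following observation twice. For numbers $x_n,\epsilon_n\in[0,\infty)$,
\begin{equation}\label{eq-boot}
\sum_k\epsilon_k<\infty\ \text{ and }\ x_n\le\sum_{k\le n}\epsilon_kx_k\ \text{ for all }n
\quad\Longrightarrow\quad\sup_nx_n<\infty .
\end{equation}
Indeed, if $\sum_{k>K}\epsilon_k\le\frac12$, then
$\max_{k\le n}x_k\le\sum_{k\le K}\epsilon_kx_k+\frac12\max_{k\le n}x_k$.

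Theorem \ref{thm-KK} requires only the case $m=1$ of the following lemma, which is due to Bo\.zejko
\cite{Bozejko}.

\begin{lemma}\label{lem-lower}
One has $\sup_{n,m}\|\mu_{n,m}^{-1}\|<\infty$.
\end{lemma}
\begin{proof}
Let $p_\Omega$ be the projection onto $F_0$. Since $\Phi(p_\Omega)=1$, we have $\Psi(1)=p_\Omega$,
that is,
\begin{equation}\label{eq-vac}
\sum_{i=0}^p(-1)^iY_{p,i}=0\quad(p\ge1),\qquad\text{where }
Y_{p,i}=\mu_{p-i,i}(1\otimes\Delta_i)\mu_{p-i,i}^* .
\end{equation}
Hence $\|\xi\|^2\le\sum_{i=1}^p\theta^{i(i-1)/2}\|\mu_{p-i,i}^*\xi\|^2$ for $\xi\in F_p$. Put
$\beta_p=\|\mu_{p-1,1}^{-1}\|^2$. The identity
\begin{equation}\label{eq-ass}
\mu_{p-i,i}(1\otimes\mu_{i-1,1})=\mu_{p-1,1}(\mu_{p-i,i-1}\otimes1)
\end{equation}
gives $\|\mu_{p-i,i}^*\xi\|^2\le C\beta_i\|\mu_{p-1,1}^*\xi\|^2$. So
$\beta_p\le C\sum_{i=1}^p\theta^{i(i-1)/2}\beta_i$, and $\beta=\sup_p\beta_p$ is finite by
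\eqref{eq-boot}. By \eqref{eq-ass} and induction on $j$, we get $\|\mu_{n,j}^{-1}\|^2\le(C\beta)^j$
for all $n$ and $j$.

Now let $n\ge1$, and apply $\Psi$ to the projection onto $\bigoplus_{p\ge n}F_p$. The result is
block diagonal and vanishes in degrees below $n$. Its block in degree $n+j$ is
$X_j=\sum_{i=0}^j(-1)^iY_{n+j,i}$. By \eqref{eq-vac},
\[
\|X_j\|\le\epsilon_j:=C\sum_{i>j}\theta^{i(i-1)/2}.
\]
Applying $\Phi$, we obtain $1=\sum_{j=0}^m\mu_{n+j,m-j}(X_j\otimes1)\mu_{n+j,m-j}^*$ on $F_{n+m}$.
Since $\mu_{n+j,m-j}(\mu_{n,j}\otimes1)=\mu_{n,m}(1\otimes\mu_{j,m-j})$, every $\xi\in F_{n+m}$
satisfies
\[
\|\xi\|^2\le\sum_{j=0}^m\epsilon_j\|\mu_{n+j,m-j}^*\xi\|^2
\le C\sum_{j\ge0}\epsilon_j(C\beta)^j\,\|\mu_{n,m}^*\xi\|^2 .
\]
The series converges and does not depend on $n$ or $m$.
\end{proof}

\subsection{$KK$-theory}\label{ss-KK}
Our reference for $KK$-theory is \cite{Blackadar}; Kasparov products are written as compositions.
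By a \emph{path} of Hilbert space operators we mean a bounded $*$-strongly continuous family indexed
by $[0,1]$. A path is \emph{compact} if it is norm continuous with compact values. The paths on a
Hilbert space form a $\Cs$-algebra, in which the compact paths form a closed ideal. We write
$\equiv$ for equality modulo compact paths.

Let $A$ be separable and unital, and let $S:\calH^-\to\calH^+$ be an isometry of separable Hilbert
spaces with finite-dimensional cokernel. Let $\phi_t^\pm:A\to\lL_A(\calH^\pm\otimes A)$ be pointwise
strictly continuous families of unital $*$-homomorphisms. Suppose that
\begin{equation}\label{eq-kasp}
t\mapsto\phi_t^+(x)(S\otimes1)-(S\otimes1)\phi_t^-(x)\quad\text{belongs to }
C([0,1],\lK(\calH^-,\calH^+)\otimes A)
\end{equation}
for all $x$ in a self-adjoint generating set, and hence for all $x\in A$. Then the triples
\[
[\phi_t^+,\phi_t^-,S]:=\left((\calH^+\oplus\calH^-)\otimes A,\ \phi_t^+\oplus\phi_t^-,\
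\left[\begin{smallmatrix}0&S\\S^*&0\end{smallmatrix}\right]\otimes1\right)
\]
form a homotopy of Kasparov bimodules, so their class in $KK(A,A)$ is independent of $t$.

\section{Proof of the $KK$-equivalence}

\subsection{Case of finitely many generators}
Let $T$, $H_\lR$ and $A$ be as in Theorem \ref{thm-KK}. To make room for a rotation, put
$\hat H=H\otimes\lC^3$ and $\hat T=T\otimes\Sigma$, where $\Sigma$ is the flip of
$\lC^3\otimes\lC^3$. This is again a twist. Its Fock space $\hat F$ has
$\hat F_n=H^{\otimes n}\otimes(\lC^3)^{\otimes n}$, and we call the $\lC^3$-legs \emph{colours}. Let
$c_0,c_+,c_-$ be an orthonormal basis of $\lC^3$. For $t\in[0,1]$ put
\[
v_t=tc_0+\sqrt{1-t^2}\,c_+,\qquad\hat\ell^t_i=\ell(e_i\otimes v_t),\qquad
\hat r_j=r(e_j\otimes c_0).
\]
Let $\hat\kappa_{ji}$ act on $\hat F_n$ as $\kappa_{ji}\otimes1$. For $\hat T$, the formulas
\eqref{eq-wick} and \eqref{eq-comm} read
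\begin{align}
\ell(e_i\otimes w)^*\ell(e_j\otimes v)
&=\delta_{ij}\langle w,v\rangle+\sum_{k,l}T^{ik}_{jl}\,\ell(e_k\otimes v)\ell(e_l\otimes w)^*,
\notag\\
[r(e_j\otimes w)^*,\ell(e_i\otimes v)]&=\langle w,v\rangle\hat\kappa_{ji}.\label{eq-hatcomm}
\end{align}
In particular, $\|\hat\kappa_{ji}|_{\hat F_n}\|\le\theta^n$, and $\hat\kappa_{ji}^*$ acts as
$\kappa_{ji}^*\otimes1$. The $\hat\ell^t_i$ satisfy \eqref{eq-wick} for each $t$, and likewise the
$\hat r_j$ satisfy the same relations as the $r_j$.

Let $V=\bigcap_j\ker\hat r_j^*$, a graded subspace of $\hat F$, and let $\Pi$ be the projection onto
$V$. The complement $V^\perp$ is the closed span of the tensors whose last colour is $c_0$. It is
invariant under $\hat\ell^t_i$, $\hat\kappa_{ji}$ and $\hat\kappa_{ji}^*$. Thus $V$ reduces
$\hat\kappa_{ji}$. Put
\[
b^t_i=\Pi\hat\ell^t_i|_V,\qquad\text{so that}\quad b^t_i\Pi=\Pi\hat\ell^t_i\quad\text{and}\quad
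b_i^{t*}=\hat\ell_i^{t*}|_V .
\]

\begin{lemma}\label{lem-pi}
There is a point-norm continuous family of unital $*$-homomorphisms
$\pi_t:\calT\to\lB(V)\otimes\calT$ such that
\begin{equation}\label{eq-pi}
\pi_t(\ell_i)=b^t_i\otimes1+t\sum_j\hat\kappa_{ji}\otimes\ell_j .
\end{equation}
For each $h\in H_\lR$ there is $G(h)\in\lK(V)\otimes A$ such that
\begin{equation}\label{eq-pis}
\pi_t(s(h))=(b^t(h)+b^t(h)^*)\otimes1+tG(h).
\end{equation}
In particular, $\pi_t(A)\subset\lB(V)\otimes A\subset\lL_A(V\otimes A)$.
\end{lemma}
\begin{proof}
By the mirror version of Lemma \ref{lem-wold}, there is a unitary $Z:V\otimes F\to\hat F$ with
$Z(\zeta\otimes e_{j_1}\otimes\dots\otimes e_{j_n})=\hat r_{j_n}\cdots\hat r_{j_1}\zeta$. Let
$\zeta\in V$. By \eqref{eq-hatcomm}, $\hat r_m^*\hat\ell^t_i\zeta=t\hat\kappa_{mi}\zeta$. Since
$\hat r_m^*\hat r_j=\delta_{mj}$ on $V$, the vector
$t\sum_j\hat r_j\hat\kappa_{ji}\zeta\in V^\perp$ has the same image under every $\hat r_m^*$.
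Therefore
\begin{equation}\label{eq-split}
\hat\ell^t_i\zeta=b^t_i\zeta+t\sum_j\hat r_j\hat\kappa_{ji}\zeta .
\end{equation}
As $\hat\ell^t_i$ commutes with the $\hat r_j$, it follows that $Z^*\hat\ell^t_iZ$ is the right-hand
side of \eqref{eq-pi}. On the other hand, Lemma \ref{lem-wold} shows that $(\hat\ell^t_i)_i$ is
unitarily equivalent to a multiple of $(\ell_i)_i$. Hence \eqref{eq-pi} defines a $*$-homomorphism
on $\calT$. Continuity in $t$ is clear on the generators.

Let $h=\sum_i\alpha_ie_i\in H_\lR$ and put $\hat\kappa_j(h)=\sum_i\alpha_i\hat\kappa_{ji}$. Then
\eqref{eq-pis} holds with $G(h)$ the restriction to $V\otimes F$ of
\[
G=\sum_j\bigl(\hat\kappa_j(h)\otimes\ell_j+\hat\kappa_j(h)^*\otimes\ell_j^*\bigr).
\]
Applying \eqref{eq-inv} $n$ times gives $T_n\cdots T_1(h\otimes\xi)=\sum_my_m\xi\otimes h_m$ for
$\xi\in H^{\otimes n}$, where $h_m\in H_\lR$ and each $y_m$ is a tensor product of self-adjoint
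operators on $H$. The deformed and undeformed adjoints of $\hat\kappa_j(h)$ agree. So on
$\hat F_n\otimes F$ we have
\[
G=\sum_m(y_m\otimes1)\otimes s(h_m)\in\lB(\hat F_n)\otimes A .
\]
The norms of these blocks are $O(\theta^n)$, whence $G\in\lK(\hat F)\otimes A$. Compressing by
$\Pi\otimes1$ finishes the proof.
\end{proof}

We now locate the ``vertices'' and ``edges'' inside $V$. By Lemma \ref{lem-wold}, the map
$I_t\xi=\hat\ell^t(\xi)\Omega$ is an isometry $F\to\hat F$ which intertwines $\ell_i,\ell_i^*$ with
$\hat\ell^t_i,\hat\ell^{t*}_i$. Define
\[
J^\pm_t:F\otimes H\to V,\qquad J^\pm_t(\xi\otimes h)=\Pi\,r(h\otimes c_\pm)I_t\xi .
\]
The families $I_t$ and $J_t^\pm$ are bounded, homogeneous, and continuous in each degree. Since
each degree is finite dimensional, they are paths.

\begin{lemma}\label{lem-U}
The operators $J_t^\pm$ are bounded below, uniformly in $t$. The isometries
$U_t^\pm=J_t^\pm|J_t^\pm|^{-1}$ form paths, and
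$U_t^{\pm*}b^t_iU_t^\pm\equiv\ell_i\otimes1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem-lower} for $\hat T$, the concatenation map $M:\hat F\otimes\hat H\to\hat F$ is
bounded below by some $c>0$. We have $V^\perp=M(\hat F\otimes(H\otimes c_0))$. So for
$y\in\hat F\otimes(H\otimes c_\pm)$,
\[
\|\Pi My\|=\operatorname{dist}(My,V^\perp)
\ge c\operatorname{dist}\bigl(y,\hat F\otimes(H\otimes c_0)\bigr)=c\|y\| .
\]
Thus $J_t=J_t^\pm$ is bounded below by $c$, and $U_t^\pm$ is a path by functional calculus.

Clearly $b^t_iJ_t=J_t(\ell_i\otimes1)$. Moreover,
\[
\bigl(b_i^{t*}J_t-J_t(\ell_i^*\otimes1)\bigr)(\xi\otimes h)
=[\hat\ell_i^{t*},\Pi\,r(h\otimes c_\pm)]\,I_t\xi .
\]
The commutator is a compact path, by \eqref{eq-hatcomm} and the formula
$[\hat\ell^t_i,\Pi]=t\sum_j\hat r_j\hat\kappa_{ji}\Pi$, which follows from \eqref{eq-split}. Hence
$J_t^*b_i^t\equiv(\ell_i\otimes1)J_t^*$. Consequently $J_t^*J_t$, and so $|J_t|$, commutes with
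$\ell_i\otimes1$ modulo compact paths. We conclude that
$U_t^{\pm*}b^t_iU_t^\pm=|J_t|(\ell_i\otimes1)|J_t|^{-1}\equiv\ell_i\otimes1$.
\end{proof}

Let $N_t^\pm$ be the range of $J_t^\pm$. It is closed and orthogonal to $\Omega$.

\begin{lemma}\label{lem-reduce}
The subspaces $\lC\Omega\oplus N_t^+$ and $N_t^-$ reduce all the operators $b_i^t$ and
$\hat\kappa_{ji}$.
\end{lemma}
\begin{proof}
The part of $N_t^\pm$ of degree $n+1$ is $\Pi(H^{\otimes(n+1)}\otimes v_t^{\otimes n}\otimes c_\pm)$.
It is invariant under $\hat\kappa_{ji}$ and $\hat\kappa_{ji}^*$, which commute with $\Pi$ and do not
act on colours. For $n\ge1$ it is spanned by the images under the $b_j^t$ of the part of degree $n$.
In the lowest degrees we have
\begin{equation}\label{eq-low}
b_i^t\Omega=\sqrt{1-t^2}\,e_i\otimes c_+,\qquad b_i^{t*}\Omega=0,\qquad
b_i^{t*}(H\otimes c_+)\subset\lC\Omega,\qquad b_i^{t*}(H\otimes c_-)=0 .
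\end{equation}
So only invariance under $b_i^{t*}$ in higher degrees remains. Compressing the Wick relations for
the operators \eqref{eq-pi} to $V\otimes\Omega$ gives
\begin{equation}\label{eq-typeB}
b_i^{t*}b_j^t=\delta_{ij}-t^2\sum_m\hat\kappa_{mi}^*\hat\kappa_{mj}
+\sum_{k,l}T^{ik}_{jl}\,b_k^tb_l^{t*},
\end{equation}
and the invariance follows by induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-KK}]
Put $\calH^-=F\otimes H$ and $\calH^+=\lC\Omega\oplus\calH^-$, and let $S:\calH^-\to\calH^+$ be the
inclusion. Extend $U_t^+$ to an isometry $\calH^+\to V$ by $\Omega\mapsto\Omega$. By Lemmas
\ref{lem-pi} and \ref{lem-reduce}, the formula
\[
\phi_t^\pm(x)=(U_t^\pm\otimes1)^*\pi_t(x)(U_t^\pm\otimes1)
\]
defines pointwise strictly continuous families of unital $*$-homomorphisms
$A\to\lL_A(\calH^\pm\otimes A)$. Let $h\in H_\lR$. By \eqref{eq-pis} and Lemma \ref{lem-U}, the
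operators $\phi_t^-(s(h))$ and $\phi_t^+(s(h))$ differ from $s(h)\otimes1_H\otimes1_A$ and
$0\oplus(s(h)\otimes1_H\otimes1_A)$, respectively, by norm continuous families in
$\lK(\calH^\pm)\otimes A$. So \eqref{eq-kasp} holds, and the class of $[\phi_t^+,\phi_t^-,S]$ is
independent of $t$. We compute it at both endpoints.

At $t=0$, formula \eqref{eq-pis} shows that $\phi_0^\pm=\rho^\pm\otimes1_A$ for unital
representations $\rho^\pm$ of $A$ on the Hilbert spaces $\calH^\pm$. Together with $S$ they define
$\gamma\in KK(A,\lC)$, and our class is $\iota\circ\gamma$. Since $S^*:\calH^+\to\calH^-$ has index
one, $\gamma\circ\iota=\id_\lC$.

At $t=1$, \eqref{eq-pi} and \eqref{eq-low} show that $\Omega\otimes A$ reduces $\pi_1(A)$, and that
$A$ acts on it by left multiplication. The unitary of $\lC^3$ which fixes $c_0$ and exchanges $c_+$
and $c_-$ induces a unitary of $\hat F$. This unitary commutes with $\hat\ell_i^1$,
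$\hat\kappa_{ji}$ and $\Pi$, and it carries $J_1^+$ to $J_1^-$. Therefore $\phi_1^+$ is the direct
sum of the left multiplication on $\Omega\otimes A$ and $\phi_1^-$. Thus $[\phi_1^+,\phi_1^-,S]$ is
the sum of the identity correspondence and a degenerate Kasparov bimodule. We conclude that
$\iota\circ\gamma=\id_A$.
\end{proof}

\begin{remark}
For $T=0$ the words in $e_1,\dots,e_d$ are the vertices of a rooted tree, and $S$ sends each edge to
its endpoint farther from the root. In general, $\phi_t^+$ plays the role of the deformed vertex
representations of \cite{JV}\cite{PS}. The new feature for $T\ne0$ is that the edge correspondence
$\phi_t^-$ has to move as well. For scalar $q$, \eqref{eq-typeB} is the commutation relation of the
type B Fock space of Bo\.zejko, Ejsmont and Hasebe \cite{BEH}, and $t\mapsto v_t$ is the usual
malleable deformation of $q$-Gaussian algebras (see e.g.~\cite{Avsec}).
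\end{remark}

\subsection{Case of countably many generators}
We use the following fact from \cite[\S2.4]{MN}. Let $B$ be the closure of an increasing union of
separable $\Cs$-algebras $B_n$. If there are completely positive contractions $B\to B_n$ converging
pointwise to $\id_B$, then $B$ is the homotopy colimit of the $B_n$ in $KK$-theory. In particular,
$B$ satisfies the UCT if all the $B_n$ do.

\begin{proof}[Proof of Corollary \ref{cor-gauss}]
(i) For finite $Q$ this is Theorem \ref{thm-KK}. For infinite $Q$, let $B_n\subset A_Q$ be generated
by $1,s(e_1),\dots,s(e_n)$. The operators $\ell_1,\dots,\ell_n$ satisfy
$\ell_i^*\ell_j=\delta_{ij}+q_{ij}\ell_j\ell_i^*$, so Lemma \ref{lem-wold} identifies $B_n$ with the
mixed $q$-Gaussian algebra of $(q_{ij})_{i,j\le n}$. By continuity of $K$-theory, $\lC\to A_Q$
induces an isomorphism on $K$-groups.

Let $E_n:A_Q''\to B_n''$ be the trace-preserving conditional expectation, and let $x$ be a
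polynomial in the generators. Then $E_n(x)\Omega$ is the projection of $x\Omega$ onto the Fock space
of $\lC^n$, so it is a finite sum of tensors. Hence it equals $y\Omega$ for a polynomial $y\in B_n$,
and $E_n(x)=y$ by faithfulness of the trace. Thus $E_n(A_Q)\subset B_n$, and $A_Q$ satisfies the
UCT. A $K$-theory isomorphism between UCT algebras is a $KK$-equivalence \cite[23.10.1]{Blackadar}.

(ii) By (i), the faithful trace $\mathrm{Tr}\otimes\tau$ takes a positive integer value on every
nonzero projection of $M_n(A_Q)$. Its value on the unit is $n$. Apply this to the spectral
projections of a partition of the spectrum into nonempty clopen sets.
\end{proof}

\begin{remark}
The first paragraph of this proof also gives $K_0=\lZ[1]\cong\lZ$ and $K_1=0$ for the
$q$-Araki--Woods $\Cs$-algebra of any real subspace of any Hilbert space. One takes the limit over
the finite-dimensional real subspaces.
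\end{remark}

\section{Stability of Wick algebras}

\subsection{Faithfulness of the Fock representation}
Let $\frakW_0$ be the unital $*$-algebra defined by \eqref{eq-wick}, and let $\calM_0\subset\calM$
be the space of finitely supported block matrices. By normal ordering, the linear map
\[
W:\calM_0\to\frakW_0,\qquad W(|\xi\rangle\langle\eta|)=a(\xi)a(\eta)^*,
\]
is onto. From the definition of $\Phi$ we have $\lambda(W(X))=\Phi(X)$. So Lemma \ref{lem-inverse}
gives
\begin{equation}\label{eq-coeff}
X=\Psi(\lambda(W(X)))\qquad(X\in\calM_0).
\end{equation}
In particular, $\lambda$ is injective on $\frakW_0$.

For a bounded representation of $\frakW_0$ on $\calH$, define $L_n:F_n\otimes\calH\to\calH$ by
$L_n(\xi\otimes\zeta)=a(\xi)\zeta$. Then $W(X)$ acts as $L_k(X\otimes1)L_l^*$ for
$X\in\lB(F_l,F_k)$. The relations \eqref{eq-wick} say that
$L_1^*L_1=1+(1\otimes L_1)(T\otimes1)(1\otimes L_1^*)$. Hence $\|L_1\|^2\le(1-\theta)^{-1}$, and the
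enveloping $\Cs$-algebra $\frakW$ exists.

\begin{lemma}\label{lem-row}
In every bounded representation, $\sup_n\|L_n\|<\infty$.
\end{lemma}
\begin{proof}
Let $B_k=T_\sigma$, where $\sigma\in\frakS_{2k}$ exchanges the two blocks of $k$ legs. By the braid
relation $B_k$ commutes with $P_k\otimes P_k$, so its norm on $F_k\otimes F_k$ is at most
$\theta^{k^2}$.

Consider an element of $D_{n,m}$ for which exactly $k$ of the chosen legs lie among the last $m$. It
is obtained by moving the chosen legs to the front within the first $n$ legs and within the last $m$
legs, and then exchanging the two middle blocks. No pair of legs crosses twice, so lengths add. This
gives the braided Vandermonde identity
\[
R_{n,m}=\sum_{k=0}^{\min(n,m)}(1\otimes B_k\otimes1)(R_{n-k,k}\otimes R_{k,m-k}).
\]
In the Fock representation $L_n$ restricts to $\mu_{n,m}$ on $F_n\otimes F_m$. So in that
representation the identity means
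\[
L_n^*L_n=\sum_{k=0}^n(\mu_{n-k,k}\otimes1)
\Bigl(1_{F_{n-k}}\otimes\bigl[(1\otimes L_k)(B_k\otimes1)(1\otimes L_k^*)\bigr]\Bigr)
(\mu_{n-k,k}^*\otimes1).
\]
Both sides are matrices over $\frakW_0$, and $\lambda$ is injective on $\frakW_0$. Hence the formula
holds in every representation. Thus $\|L_n\|^2\le C\sum_{k\le n}\theta^{k^2}\|L_k\|^2$, and
\eqref{eq-boot} applies.
\end{proof}

\begin{proposition}\label{prop-faithful}
The Fock representation $\lambda:\frakW\to\calT$ is an isomorphism.
\end{proposition}
\begin{proof}
Represent $\frakW$ faithfully and put $c=\sup_n\|L_n\|^2$. Let $x\in\frakW_0$ have degree at most
$p$. Then $x=W(X)$ with $X_{kl}=0$ unless $k,l\le p$. By \eqref{eq-coeff},
\[
\|x\|_\frakW\le c\sum_{k,l\le p}\|X_{kl}\|\le c\,(p+1)^2\|\Psi\|\,\|\lambda(x)\|,
\]
where $\|\Psi\|$ is the norm of $\Psi$ on $\lB(F)$. Apply this to $(x^*x)^m$, which has degree at
most $2mp$. Taking $2m$-th roots and letting $m\to\infty$ gives $\|x\|_\frakW\le\|\lambda(x)\|$.
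\end{proof}

\subsection{The isomorphism with $\calE_d$}
The last step follows the plan Kuzmin \cite{Kuzmin} used for scalar $q$: identify the
gauge-invariant part, classify the quotient by the compacts, and then classify the extension. Here
the first task is handled by Lemma \ref{lem-lower}, and the invariant comes from Theorem
\ref{thm-KK}.

From now on $L_n$ refers to the Fock representation. By \eqref{eq-upper} and Lemma \ref{lem-lower},
the spectra of the operators $L_n^*L_n\in\lB(F_n)\otimes\calT$ lie in one compact subset of
$(0,\infty)$. So $\Lambda_n=L_n|L_n|^{-1}$ is an isometry from $F_n\otimes F$ onto
$\bigoplus_{p\ge n}F_p$ with entries in $\calT$. In particular, the operators
$S_i=\Lambda_1(e_i\otimes\,\cdot\,)\in\calT$ are isometries of degree one with
\begin{equation}\label{eq-cuntz}
\sum_iS_iS_i^*=1-p_\Omega .
\end{equation}
Since $\Omega$ is cyclic, $\lK(F)\subset\calT$. Put $\calO=\calT/\lK(F)$, write $\dot x$ for the
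image of $x\in\calT$, and let $\calC\subset\calO$ be the image of the degree-preserving part of
$\calT$.

\begin{lemma}\label{lem-core}
If $d\ge2$, then $\calC$ is a UHF algebra.
\end{lemma}
\begin{proof}
We have $\ell_iL_n=L_{n+1}(\ell_i\otimes1)$. Splitting the sum $R_{1,n+m-1}$ after its first $n$
terms gives
\[
\ell_i^*L_n=L_{n-1}(\ell_i^*\otimes1)+\sum_jL_n(\kappa_{ji}^*\otimes\ell_j^*),
\]
and the last sum has norm $O(\theta^n)$. Let $x$ be a degree-preserving $*$-polynomial in the
$\ell_i$, and put $x_n=x|_{F_n}$. It follows that $\|xL_n-L_n(x_n\otimes1)\|\to0$, and the same holds
for $x^*$. Hence $\|[L_n^*L_n,x_n\otimes1]\|\to0$. By functional calculus,
$\|x\Lambda_n-\Lambda_n(x_n\otimes1)\|\to0$.

The projection $1-\Lambda_n\Lambda_n^*$ has finite rank. So the image of
$\Lambda_n(\lB(F_n)\otimes1)\Lambda_n^*$ in $\calC$ is a unital copy of $M_{d^n}(\lC)$, and its
distance from $\dot x$ tends to zero. Averaging over the gauge action shows that these elements
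$\dot x$ are dense in $\calC$. A separable unital $\Cs$-algebra which is locally approximated by
unital full matrix subalgebras is UHF \cite[Theorem 1.13]{Glimm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-wick}]
By Proposition \ref{prop-faithful} it remains to show that $\calT\cong\calE_d$. If $d=1$, then
$\ell_1$ is a weighted shift whose weights converge. So $\calT$ is generated by the unilateral shift
$S_1$. Assume from now on that $d\ge2$.

Since $\ell_i=(\ell_iS_1^*)S_1$, the algebra $\calO$ is generated by $\calC$ and $\dot S_1$.
Conjugation by $\dot S_1$ is an isomorphism of $\calC$ onto a proper corner of $\calC$. The crossed
product of a UHF algebra by such an endomorphism is simple and purely infinite
\cite[Theorem 3.1]{Rordam}. It is nuclear, being a corner of a crossed product of an AF algebra by
$\lZ$. As $\calO$ is a nonzero quotient of this crossed product, it is a unital Kirchberg algebra.

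By Theorem \ref{thm-KK} with $H_\lR=H$, the inclusion $\lC\to\calT$ is a $KK$-equivalence. The
extension $0\to\lK(F)\to\calT\to\calO\to0$ is semisplit, so $\calO$ satisfies the UCT. By
\eqref{eq-cuntz}, $[p_\Omega]=(1-d)[1]$ in $K_0(\calT)$. Hence
\[
(K_0(\calO),[1],K_1(\calO))\cong(\lZ/(d-1)\lZ,\,1,\,0).
\]
Unital UCT Kirchberg algebras are classified by this invariant (the Kirchberg--Phillips theorem
\cite{Phillips}), so $\calO\cong\calO_d$.

Let $z_1,\dots,z_d$ be Cuntz isometries generating $\calO$. The unitary $\sum_iz_i\dot S_i^*$ has
Fredholm index zero, because $K_1(\calO)=0$. It therefore lifts to a unitary $u\in\calT$. The
isometries $uS_i$ lift the $z_i$, so they define a representation $\rho$ of $\calE_d$ on $F$ with
$\rho(\calE_d)+\lK(F)=\calT$. Their defect projection $up_\Omega u^*$ has rank one. Hence $\rho$ is
the direct sum of the defining representation of $\calE_d$ on the full Fock space and a
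representation vanishing on the compact operators. By Voiculescu's theorem \cite{Voiculescu}, there
is a unitary $Y$ from the full Fock space onto $F$ such that $\rho(x)-YxY^*$ is compact for all
$x\in\calE_d$. Therefore $\calT=Y\calE_dY^*$.
\end{proof}

\begin{remark}
The isomorphism $\calT\cong\calE_d$ need not respect the Gaussian subalgebras. We do not know
whether the $q$-Gaussian $\Cs$-algebra on $2\le d<\infty$ generators is independent of $q$. Corollary
\ref{cor-gauss} shows that $KK$-theory cannot distinguish these algebras.
\end{remark}

\end{document}
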